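# Minimizing cones in the Alt–Phillips problem and the variational speed of fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study homogeneous minimizers of the Alt–Phillips energy with exponent $0<\gamma<1$. The radial cone is shown to be a minimizer precisely when an explicit number is at least the Benguria–Depassier speed of an associated reaction diffusion front. This speed can be computed, which decides the minimality of the radial cone for every $\gamma$ and every dimension $d$. For $d\ge5$ the condition is $\gamma\ge 2/(d-2)$, so singular minimizers exist for every $\gamma\in(0,1)$. The same front yields a minimality criterion for nonradial solutions. With it we prove the conjecture of Savin and Yu that their axially symmetric cone is a minimizer for $d\ge4$ and $\gamma$ close to 1.

*MSC:* 35R35, 35J61, 35C07, 49K20

## 1 Introduction

This paper concerns the singularities of nonnegative minimizers of the Alt–Phillips energy

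$$
E(u;B)=\int_B\Big(\frac12|\nabla u|^2+\frac1\gamma u^\gamma\Big),\qquad 0<\gamma<1. \tag{1}
$$

We call $u\ge0$ a *minimizer* in $\mathbb R^d$ if $E(u;B)\le E(v;B)$ for every ball $B$ and every $v\ge0$ with $v-u\in H^1_0(B)$. Minimizers are of class $C^1$ [11] and satisfy

$$
\Delta u=u^{\gamma-1}\quad\text{in }\{u>0\}. \tag{2}
$$

A *cone* is a nonzero, nonnegative $C^1$ solution of (2) that is homogeneous of degree $\beta=2/(2-\gamma)$. It is *singular* if it is not a multiple of $(x\cdot e)_+^\beta$. Minimizing cones arise as blow-ups at free boundary points. The regularity of the free boundary is therefore governed by the least dimension $d^*(\gamma)$ in which a singular minimizing cone exists (see [1, 14]).

Alt and Phillips [1] proved that $d^*(\gamma)\ge3$. In the limiting Alt–Caffarelli problem, $\gamma=0$, there are no singular minimizing cones for $d\le4$ [7], and De Silva and Jerison [5] found an axially symmetric one for $d=7$. For $\gamma<2/3$, stable axially symmetric cones with an isolated singularity have been excluded in low dimensions [8].

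The closest earlier work is that of Savin and Yu [12, 13], which concerns $\gamma$ close to 1. In that regime they prove that the radial cone

$$
u_0(x)=k^{-\beta/2}|x|^\beta,\qquad k=\beta(\beta+d-2), \tag{3}
$$

is a minimizer for $d\ge3$. For $d\ge4$ they also construct an analogue of the De Silva–Jerison cone, whose zero set has positive density. They conjecture that it is a minimizer [12].

Our aim is to settle this conjecture and to determine the full range of minimality of (3). For the radial cone we find (Theorem 1) that $u_0$ is a minimizer in $\mathbb R^d$, $d\ge2$, if and only if $d\ge3$ and $\gamma\ge\gamma_d$, where

$$
\gamma_3=\frac{18-8\sqrt2}{7}\approx0.955,\qquad \gamma_4=2-\frac2{\sqrt3}\approx0.845,\qquad \gamma_d=\frac2{d-2}\quad(d\ge5). \tag{4}
$$

In particular,

$$
d^*(\gamma)\le\max\{5,\ \lceil 2+2/\gamma\rceil\}\qquad\text{for all }0<\gamma<1. \tag{5}
$$

To our knowledge, even the finiteness of $d^*(\gamma)$ had not been established on the whole interval.

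For the axially symmetric cone we prove existence and minimality (Theorem 3) whenever $d\ge4$ and $\bar\gamma_d<\gamma<1$, where

$$
\bar\gamma_4=\frac{46}{47},\qquad \bar\gamma_5=\frac{14}{15},\qquad \bar\gamma_d=\frac d{d+1}\quad(d\ge6). \tag{6}
$$

The thresholds (4) are sharp. We do not claim that (5) or (6) is.

The method comes from the work of Benguria and Depassier [2, 3] on the speed of fronts. They multiply the phase plane equation by a monotone trial function, integrate by parts, and remove the unknown slope by a pointwise inequality. Here each of their trial functions becomes a competitor for the cone, and the slope that saturates their inequality gives a lower bound for the energy.

Three other ingredients are borrowed. The relation between front speeds and exponentially weighted energies appears in [10]. Our explicit front is of the kind found by Hadeler and Rothe [6]. The lower bound is a subcalibration in the spirit of [4], reduced to one differential inequality as in Lawlor's criterion for minimal cones [9]. All proofs below are self-contained.

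Section 2 contains the variational principle and the classification of radial cones. Section 3 gives the minimality criterion, and Section 4 applies it to axially symmetric cones. The existence of these cones in the range (6) is proved in the Appendix.

## 2 Variational principle

Set

$$
s=\beta\gamma=2\beta-2\in(0,2),\qquad c=d+s,\qquad \Lambda=\frac{2k}\beta=2d-2+s,
$$

and, for $0<w\le1$,

$$
f(w)=k\,(w^{\gamma-1}-w),\qquad \Phi(w)=\int_w^1f .
$$

Then $f>0$ in $(0,1)$, $f'(1)=-\Lambda$, and $\Phi(0)<\infty$.

Consider competitors $v(x)=u_0(x)\,w(t)$, with $t=\log|x|$. We assume that $0\le w\le1$, that $\int e^{ct}\dot w^2dt<\infty$, and that $w=1$ for large $t$. In polar coordinates the energy density of $v$ is a constant multiple of

$$
e^{ct}\Big[\frac12(\dot w+\beta w)^2+\frac k\gamma w^\gamma\Big].
$$

Integrate the cross term by parts and use $c\beta-\beta^2=k$. For a large ball $B$ this gives

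$$
E(v;B)-E(u_0;B)=k^{-\beta}|S^{d-1}|\;\mathcal E[w],\qquad 
\mathcal E[w]=\int_{\mathbb R}e^{ct}\Big(\frac12\dot w^2-\Phi(w)\Big)dt. \tag{7}
$$

The Euler–Lagrange equation of $\mathcal E$ is $\ddot w+c\dot w=f(w)$. It describes a front of speed $c$ in which $w=0$ invades the unstable state $w=1$. In terms of the slope $q(w)=\dot w$ it reads $c=f/q-q'$.

Let $\mathcal D$ be the set of $g\in C^1(0,1)$ with $g>0$, $g'>0$ and $\int_0^1g<\infty$. With this orientation, the functional of [2, 3] and the associated speed are

$$
\mathcal J[g]=\frac{2\int_0^1\sqrt{f\,g\,g'}\,dw}{\int_0^1g\,dw},\qquad c_*=\sup_{g\in\mathcal D}\mathcal J[g]. \tag{8}
$$

We also need the numbers

$$
\nu_3=\sqrt2-\tfrac12,\qquad \nu_4=\sqrt3-1,\qquad \nu_d=\frac1{d-3}\quad(d\ge5). \tag{9}
$$

The condition $\gamma\ge\gamma_d$ is equivalent to $\beta-1\ge\nu_d$, that is, to $s\ge2\nu_d$.

**Theorem 1 (Variational characterization of minimality).** *Let $d\ge2$ and $0<\gamma<1$. The radial cone $u_0$ is a minimizer if and only if $c\ge c_*$. The value of $c_*$ is as follows.*

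*i) If $\gamma<2/3$, then $c_*=(1+s)\sqrt{\Lambda/s}$, and the supremum in (8) is attained.*

*ii) If $\gamma\ge2/3$, then $c_*=2\sqrt\Lambda$.*

*Consequently, $u_0$ is a minimizer if and only if $d\ge3$ and $\gamma\ge\gamma_d$.*

*Proof.* We begin by computing $c_*$. For $b\ge\sqrt{\Lambda/s}$ let $q(w)=\beta b\,(w^{\gamma/2}-w)$. Since $w^{\gamma/2-1}\ge1$,

$$
\frac fq-q'=\frac12\Big(\frac\Lambda b-sb\Big)w^{\gamma/2-1}+\frac\Lambda{2b}+\beta b\ \le\ b+\frac\Lambda b .
$$

Multiply by $g\in\mathcal D$ and integrate by parts. The boundary terms vanish, because $g$ is bounded near $0$ and $(1-w)g(w)\le\int_w^1g\to0$ as $w\to1$. We obtain

$$
\Big(b+\frac\Lambda b\Big)\int_0^1g\ \ge\ \int_0^1\Big(\frac{fg}q+g'q\Big)\ \ge\ 2\int_0^1\sqrt{fgg'} .
$$

Hence

$$
c_*\le b+\Lambda/b\qquad\text{for all }b\ge\sqrt{\Lambda/s}. \tag{10}
$$

For lower bounds put $\zeta=w^{1/\beta}$ and take $g_\theta=\zeta^{s/2}(1-\zeta)^{-\theta}$ with $0<\theta<1$. These functions belong to $\mathcal D$, and a change of variables gives

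$$
\mathcal J[g_\theta]=\sqrt\Lambda\;
\frac{\int_0^1\zeta^{s-1}(1-\zeta)^{-\theta}\sqrt{(1+\zeta)\big(s(1-\zeta)+2\theta\zeta\big)}\,d\zeta}
{\int_0^1\zeta^{s}(1-\zeta)^{-\theta}\,d\zeta}. \tag{11}
$$

**i) Case $\gamma<2/3$.** Here $s<1$, so we may take $\theta=s$. The square root in (11) becomes $\sqrt s\,(1+\zeta)$. Euler's Beta function satisfies $\mathrm B(s,1-s)=\mathrm B(s+1,1-s)/s$, and therefore

$$
\mathcal J[g_s]=(1+s)\sqrt{\Lambda/s}.
$$

This equals the bound (10) with $b=\sqrt{\Lambda/s}$, which proves i). Furthermore,

$$
s\,(c^2-c_*^2)=(d-1)\big(s(d-3)-2\big).
$$

Since $2\nu_d\ge1$ for $d=3,4,5$, it follows that $c\ge c_*$ exactly when $d\ge3$ and $s\ge2\nu_d$.

**ii) Case $\gamma\ge2/3$.** Here $s\ge1$, so $b=\sqrt\Lambda$ is allowed in (10). As $\theta\uparrow1$, both integrals in (11) diverge and concentrate at $\zeta=1$. Thus $\mathcal J[g_\theta]\to2\sqrt\Lambda$, which proves ii). Now

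$$
c^2-c_*^2=(d+s-2)^2-4(d-1),
$$

so $c\ge c_*$ means $s\ge2\sqrt{d-1}-d+2$. The right side equals $2$ for $d=2$, and it equals $2\nu_d$ for $d=3,4,5$. For $d\ge6$ both it and $2\nu_d$ are less than 1. Again $c\ge c_*$ exactly when $d\ge3$ and $s\ge2\nu_d$.

**Necessity of $c\ge c_*$.** Suppose that $\mathcal J[g]>c$ for some $g\in\mathcal D$, and let $V(w)=\int_w^1 1/g$. Define $w(t)$ by

$$
V(w(t))=e^{-ct}/c
$$

when $e^{-ct}/c<V(0)$, and put $w(t)=0$ otherwise. Then $w$ increases to 1, and $e^{ct}\dot w=g(w)$ wherever $w>0$. A change of variables and Fubini's theorem give

$$
\int e^{ct}\dot w^2\,dt=\int_0^1g,\qquad \int e^{ct}\,\Phi(w)\,dt=\frac1{c^2}\int_0^1\frac fV .
$$

We have $Vg^2\le(1-w)g\to0$ as $w\to1$, so integration by parts yields $\int_0^1Vgg'\le\frac12\int_0^1g$. By the Cauchy–Schwarz inequality,

$$
\Big(\int_0^1\sqrt{fgg'}\Big)^2\le\frac12\int_0^1\frac fV\ \int_0^1g .
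$$

Therefore

$$
\mathcal E[w]\le\frac12\Big(1-\frac{\mathcal J[g]^2}{c^2}\Big)\int_0^1g<0 .
$$

The function $w_\delta=\min\{1,w+\delta\}$ equals 1 for large $t$. By monotone convergence, $\mathcal E[w_\delta]\to\mathcal E[w]$ as $\delta\downarrow0$. In view of (7), $u_0$ is not a minimizer.

**Sufficiency of $c\ge c_*$.** In both cases above, $c\ge c_*$ implies $d\ge3$ and $\beta-1\ge\nu_d$. With $r=|x|$ we have $r\,\partial_r^2u_0=(\beta-1)\,\partial_ru_0$. Minimality now follows from Theorem 2 below, with $m=d$ and $\ell=0$. The proof of that theorem does not use the present one. ∎

*Remark.* By Hardy's inequality, $u_0$ is linearly stable exactly when $c\ge2\sqrt\Lambda$. This condition is not new (see [12]). Theorem 1 shows that stability implies minimality when $\gamma\ge2/3$, where the front is pulled. For $\gamma<2/3$ the front is pushed. The cone is stable without being a minimizer precisely when $d=6$ and $(3-\sqrt5)/2\le\gamma<1/2$, or $d\ge7$ and $\gamma<2/(d-2)$.

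## 3 A sufficient condition for minimality

We now use the front of Section 2 to bound the energy from below, for solutions that need not be radial or homogeneous. Write $X=(x,y)\in\mathbb R^m\times\mathbb R^\ell$ and $r=|x|$, where $m\ge3$ and $\ell\ge0$.

**Theorem 2.** *Let $u=U(r,y)$ be a nonnegative $C^1$ solution of (2) in $\mathbb R^{m+\ell}$. Suppose that $U(0,y)=0$ and $U(\cdot,y)\not\equiv0$ for every $y$, and that*

$$
U_r>0,\qquad rU_{rr}\ge\nu_m\,U_r\qquad\text{in }\{U>0\}. \tag{12}
$$

*Then $u$ is a minimizer.*

No symmetry is required of the competitors. The necessity part of Theorem 1 shows that the constant $\nu_m$ cannot be lowered.

*Proof.* **The slope function.** Write $\nu=\nu_m$. Let $j=\sqrt{m-1}$ for $m=3,4$, and $j=m-3$ for $m\ge5$. From (9) one checks that $j>1>\nu$ and

$$
j^2-(m-2+2\nu)j+m-1=0,\qquad \nu j(j+2)\ge m-1. \tag{13}
$$

Define a bounded positive $C^1$ function by

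$$
p(\zeta)=1+j(1-\zeta)\quad(0\le\zeta\le1),\qquad p(\zeta)=\zeta^{-j}\quad(\zeta\ge1).
$$

The first branch is the slope $q$ of Section 2 with $b=1+j$, written as $p=\zeta+\dot\zeta$. Set

$$
T(\zeta)=\zeta\,p'\,(p-\zeta)+(m-1)(\zeta p-1)+\nu(p^2-1).
$$

Using the identity in (13), we find

$$
T=\big[\nu j(j+2)-(m-1)\big](1-\zeta)^2\qquad(\zeta\le1),
$$

$$
\zeta\,T'=2j(j-\nu)\big(\zeta^{-2j}-\zeta^{1-j}\big)\qquad(\zeta>1).
$$

Hence both $T$ and $p^2-1$ are nonnegative for $\zeta\le1$ and nonpositive for $\zeta\ge1$.

**The vector field.** By (12), $U(\cdot,y)$ vanishes on an interval $[0,r_0(y)]$ and is strictly increasing and convex beyond it. For $z>0$ the equation $U(\sigma,y)=z$ therefore defines a smooth function $\sigma(z,y)>0$. Put $\zeta=\sigma/r$ and

$$
P(X,z)=\Big(p(\zeta)\,U_r(\sigma,y)\,\frac xr,\ \ \nabla_yU(\sigma,y)\Big).
$$

Because $j>1$, this field is $C^1$ on $\mathbb R^{m+\ell}\times(0,\infty)$, including at $r=0$. Also $P(X,u(X))=\nabla u(X)$ wherever $u>0$.

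Fix $\delta>0$. For $z\ge\delta$ define

$$
S(X,z)=\int_\delta^zP(X,z')\,dz',\qquad H(X,z)=\operatorname{div}_XS+\frac12|P|^2-\frac{z^\gamma}\gamma .
$$

The operator $\nabla_X+P\,\partial_z$ maps $\sigma$ to $(p\,x/r,\,0)$. Thus, with the derivatives of $U$ evaluated at $(\sigma,y)$,

$$
\begin{aligned}
H_z&=\operatorname{div}_XP+P\cdot P_z-z^{\gamma-1}\\
&=p^2U_{rr}+\frac{p'(p-\zeta)+(m-1)p}{r}\,U_r+\Delta_yU-z^{\gamma-1}.
\end{aligned}
$$

Subtracting equation (2) at the point $(\sigma,y)$ gives

$$
\sigma H_z=(p^2-1)\,(\sigma U_{rr}-\nu U_r)+T(\zeta)\,U_r . \tag{14}
$$

If $z<u(X)$, then $\zeta<1$ and (14) is nonnegative. If $z>u(X)$, then $\zeta>1$ and (14) is nonpositive. So the maximum of $H(X,\cdot)$ on $[\delta,\infty)$ is attained at $u_\delta(X)=\max\{u(X),\delta\}$.

**The comparison.** Let $v\ge0$ with $v-u\in H^1_0(B)$. Truncating $v$ at $\sup_Bu$ does not increase its energy, so we may assume that $v$ is bounded. For $v_\delta=\max\{v,\delta\}$, completing the square gives

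$$
\frac12|\nabla v_\delta|^2+\frac{v_\delta^\gamma}\gamma
=\frac12\big|\nabla v_\delta-P(X,v_\delta)\big|^2+\operatorname{div}\big[S(X,v_\delta)\big]-H(X,v_\delta). \tag{15}
$$

The same identity holds for $u_\delta$, and in that case the square vanishes on $\{u>\delta\}$. The two divergence terms have the same integral, because $u_\delta$ and $v_\delta$ have the same trace. Since $H(X,v_\delta)\le H(X,u_\delta)$, we conclude that

$$
E(v_\delta;B)-E(u_\delta;B)\ge-\frac12\int_{B\cap\{u\le\delta\}}|P(X,\delta)|^2\,dX .
$$

Now let $\delta\downarrow0$. Then $\sigma(\delta,y)\downarrow r_0(y)$, and $\nabla u=0$ on $\{u=0\}$ because $u$ is nonnegative and $C^1$. Hence $P(X,\delta)\to0$ boundedly on $B$, and $E(v;B)\ge E(u;B)$. ∎

## 4 Axially symmetric cones: a De Silva–Jerison type minimizer

In this section $d=m+1\ge4$ and $y\in\mathbb R$. We say that a cone $u=U(|x|,y)$ is of *De Silva–Jerison type* if its zero set is a solid double cone about the $y$ axis:

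$$
\{u=0\}=\{|x|\le\rho_+y\}\cup\{|x|\le-\rho_-y\},\qquad 0<\rho_\pm<\infty .
$$

This is the type of cone constructed in [12]. The next theorem applies to every such cone, so no uniqueness statement is needed.

**Theorem 3.** *Let $d\ge4$ and $\bar\gamma_d<\gamma<1$, with $\bar\gamma_d$ as in (6). Then a cone of De Silva–Jerison type exists in $\mathbb R^d$, and every such cone is a minimizer.*

Existence is proved in the Appendix. For minimality we verify (12). Set

$$
N_0=\tfrac{11}{12}\quad(d=4),\qquad N_0=\tfrac34\quad(d=5),\qquad N_0=\tfrac12\quad(d\ge6).
$$

In each case $N_0\ge\nu_{d-1}$. Minimality is therefore a consequence of Theorem 2 and the following lemma.

**Lemma 1.** *Under the hypotheses of Theorem 3, every cone of De Silva–Jerison type satisfies $U_r>0$ and $rU_{rr}>N_0U_r$ in $\{U>0\}$.*

*Proof.* Put $\varepsilon=1-\gamma$, $\Gamma=\gamma/\varepsilon$ and $A_0=(1-N_0)/\varepsilon$. In the three cases, (6) says that $\Gamma>46$, $\Gamma>14$ and $\Gamma>d$, respectively. Since $s=2\Gamma/(\Gamma+2)$ and $\gamma A_0=\Gamma(1-N_0)$, we obtain

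$$
s-1>N_0,\qquad \gamma A_0-2N_0>\frac{m-1}{4N_0}>2-s. \tag{16}
$$

On $y=0$, homogeneity gives $U_r>0$ and $rU_{rr}/U_r=s/2>s-1>N_0$. The regions $y>0$ and $y<0$ are treated alike, so we consider $h(\rho)=U(\rho,1)$ for $\rho>\rho_+$. It satisfies

$$
(1+\rho^2)h''+\Big(\frac{m-1}\rho-s\rho\Big)h'+\beta(\beta-1)h=h^{\gamma-1},\qquad h(\rho_+)=h'(\rho_+)=0. \tag{17}
$$

Wherever $h'>0$, introduce the phase variables

$$
A=\frac{\rho h'}h,\qquad N=\frac{\rho h''}{h'},
$$

and let a dot denote $\rho\,d/d\rho$. Then $\dot A=A(1+N-A)$, and (17) becomes

$$
\rho^2h^{\gamma-2}=A(N+m-1)+\rho^2\big[A(N-s)+\beta(\beta-1)\big].
$$

The logarithmic derivative of the left side is $2-(1+\varepsilon)A$. Differentiating, we find

$$
(1+\rho^2)\dot N=(N+m-1)(1-N-\varepsilon A)+\rho^2\big[N(s-1-N)+\varepsilon A(s-N)\big]. \tag{18}
$$

We claim that for all $\rho>\rho_+$,

$$
h'>0\qquad\text{and}\qquad N>N_0\max\{1,\,A/A_0\}. \tag{19}
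$$

As $\rho\downarrow\rho_+$, (17) gives $h''\sim Ch^{\gamma-1}$ with $C=(1+\rho_+^2)^{-1}$. Hence $h'>0$ there, and $h'^2\sim(2C/\gamma)h^\gamma$. It follows that $A\to\infty$ and $N/A\to\gamma/2$. By (16), $\gamma/2>N_0/A_0$, so (19) holds near $\rho_+$.

Suppose that (19) first fails at $\rho_1$. Since $h''>0$ on $(\rho_+,\rho_1)$, we have $h'(\rho_1)>0$. Two cases remain.

**i) At $\rho_1$, $N=N_0$ and $A\le A_0$.** The first term on the right of (18) is nonnegative, and the second is positive by (16). So $\dot N>0$ at $\rho_1$. This contradicts $N>N_0$ to the left of $\rho_1$.

**ii) At $\rho_1$, $N=\lambda N_0$ and $A=\lambda A_0$ with $\lambda>1$.** Then $N+\varepsilon A=\lambda$. From (18) and the equation for $A$,

$$
\begin{aligned}
(1+\rho^2)\Big(\frac{\dot N}N-\frac{\dot A}A\Big)
={}&\Big[\lambda(\gamma A_0-2N_0)-\frac{m-1}{N_0}\,\frac{\lambda-1}\lambda\Big]\\
&+\rho^2\Big[\lambda(\gamma A_0-2N_0)-(2-s)+\frac{\varepsilon sA}N\Big].
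\end{aligned}
$$

Since $(\lambda-1)/\lambda\le\lambda/4$, both brackets are positive by (16). So $N/A$ has positive derivative at $\rho_1$. This contradicts $N/A>N_0/A_0$ to the left of $\rho_1$.

Thus (19) holds, and the lemma follows by homogeneity. ∎

In particular, for $\gamma>46/47$ there is a minimizer in $\mathbb R^4$ whose zero set has positive density at an isolated singular point of the free boundary. By [7], this cannot occur for $\gamma=0$.

## Appendix

We construct a cone of De Silva–Jerison type under the hypotheses of Theorem 3. For $\gamma$ sufficiently close to 1, existence is due to Savin and Yu [12]. The shooting argument below uses only $m\ge3$ and $s\ge1$.

Let $n=s+m-1\ge3$ and $K=\beta(\beta+m-2)$. For $u=r^\beta F(y/r)$ with $F$ even, (2) reduces to

$$
(1+\eta^2)F''-n\eta F'+KF=F^{\gamma-1},\qquad F(0)=a,\quad F'(0)=0. \tag{20}
$$

The constant solution is $a_0=K^{-\beta/2}$. For $a>a_0$ we have $F''(0)<0$. Let $[0,\eta_0)$ be the maximal interval on which $F$ exists and is positive. The quantity

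$$
e(\eta)=\frac12(1+\eta^2)F'^2+\frac K2F^2-\frac{F^\gamma}\gamma
$$

is nondecreasing, since $e'=(n+1)\eta F'^2$. Define two open subsets of $(a_0,\infty)$:

$$
\begin{aligned}
\mathcal A&=\{a:\ F'<0\text{ on }(0,\eta_1]\text{ and }e(\eta_1)>0\text{ for some }\eta_1\in(0,\eta_0)\},\\
\mathcal B&=\{a:\ F'(\eta_1)>0\text{ for some }\eta_1\in(0,\eta_0)\}.
\end{aligned}
$$

**The sets are disjoint.** Suppose that $F'$ has a first positive zero. At that point $F''\ge0$, so $F\le a_0$, and in fact $F<a_0$ by uniqueness for (20). Hence $F''>0$ and $e<0$ there. It follows that $a\in\mathcal B$ and $a\notin\mathcal A$.

**The sets are nonempty.** Large values of $a$ lie in $\mathcal A$, because $e(0)>0$ for them. To treat $\mathcal B$, let $\chi=-\partial_aF'$ at $a=a_0$. Then $\chi(0)=0$, $\chi'(0)>0$, and

$$
(1+\eta^2)\chi''-(n-2)\eta\chi'+(m-1)\chi=0 .
$$

Consequently

$$
\Big[(1+\eta^2)^{1-n/2}(\eta\chi'-\chi)\Big]'=-(2-s)\,\eta\,\chi\,(1+\eta^2)^{-n/2}.
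$$

If $\chi$ were nonnegative on $(0,\infty)$, this would give $(\chi/\eta)'\le-C\eta^{n-4}$ for large $\eta$, with $C>0$. As $n\ge3$, we would get $\chi/\eta\to-\infty$, a contradiction. So $\chi$ is negative somewhere, and every $a>a_0$ close enough to $a_0$ lies in $\mathcal B$.

**The cone.** By connectedness, some $a>a_0$ lies in neither set. For this value, $F'<0$ and $e\le0$ on $(0,\eta_0)$.

Suppose that $\eta_0=\infty$. Since $F$ is bounded, $F'\to0$ along a sequence tending to infinity. Integrating (20) then gives

$$
-(1+\eta^2)^{-n/2}F'(\eta)=\int_\eta^\infty(1+\tau^2)^{-1-n/2}\,\big(F^{\gamma-1}-KF\big)\,d\tau .
$$

The left side is positive, so the decreasing function $F$ eventually falls below $a_0$. From then on $F^{\gamma-1}-KF$ is bounded below by a positive constant. This gives $-F'\ge C/\eta$ for large $\eta$, with $C>0$, which is incompatible with $F>0$.

Hence $\eta_0<\infty$. The inequality $e\le0$ gives $F'^2\le2F^\gamma/\gamma$, so the solution can stop only by reaching zero, and $F,F'\to0$ as $\eta\uparrow\eta_0$. Extend $F$ by zero beyond $\eta_0$, and evenly to $\eta<0$. Then $u=r^\beta F(y/r)$ is a cone of De Silva–Jerison type with $\rho_\pm=1/\eta_0$. This completes the proof of Theorem 3. ∎
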